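# Friction in a dense Fermi gas: kinetic limit and stopping of a tracer particle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jeblick, Mitrouskas, Petrat and Pickl showed that a particle coupled with strength one to a dense two-dimensional Fermi gas moves freely for a long time. They expected that it eventually loses its energy, and they left three dimensions open. We answer both questions in the high-density limit. In their model, free motion holds exactly for t = o(ρ^{1/2}), where ρ is the density. On the scale ρ^{1/2} the particle obeys an explicit linear Boltzmann equation for all macroscopic times. It then comes to rest and stays at rest up to any power of ρ. The same holds in higher dimensions, for a range of couplings that is optimal up to a power of a logarithm. In three dimensions at coupling one, free motion fails at every positive time.

## 1. Results

### 1.1 The model

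A tracer with position $y\in\mathbb R^d$, $d\ge2$, and momentum $P=-i\nabla_y$ interacts with an ideal Fermi gas through $g\sum_iv(x_i-y)$. Here $v\in C_c^\infty(\mathbb R^d)$ is real and nonzero, and all masses equal $1/2$. The Fermi momentum is $\kappa$, so $\kappa^2=4\pi\rho$ if $d=2$. We write $qx$ for $q\cdot x$ and put $\hat v(q)=(2\pi)^{-d}\int e^{-iqx}v(x)\,dx$.

We work in infinite volume. Let $\mathcal F$ be the fermionic Fock space over $L^2(\mathbb R^d)$, with vacuum $\Omega$ and $\{b_k,b_l^*\}=\delta(k-l)$. For $s=\pm$, *side $s$* is the set $\{s(|k|-\kappa)\ge0\}$, and $\int_s$ denotes integration over it. Side $+$ carries particles, side $-$ carries holes, and $\Omega$ is the Fermi sea. Put
$$\psi(x)=(2\pi)^{-d/2}\Big(\int_+e^{ikx}b_k\,dk+\int_-e^{-ikx}b_k^*\,dk\Big),\qquad Q(w)=\int w(x-y):\!\psi^*(x)\psi(x)\!:dx .$$
With $e_k=|k^2-\kappa^2|$ and $H_f=\int e_kb_k^*b_k\,dk$, the dynamics on $L^2(\mathbb R^d)\otimes\mathcal F$ is
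$$H=P^2+H_f+gQ(v),\qquad \Psi_t=e^{-itH}(\varphi\otimes\Omega).\tag{1}$$
This is the infinite-volume form of the model in [1], with the energy of the sea and the mean field subtracted. The effective coupling turns out to be
$$\lambda=g\,\kappa^{(d-3)/2}.$$
Throughout, $M$ is an arbitrary fixed number, $0<g\le1$, and $\kappa^{-M}\le\lambda\le1$. Signs and constant factors can be absorbed into $v$.

### 1.2 Previous results

For $d=2$ and $g=1$, free evolution was proved in [1] for $t\ll\kappa^{1/6-\epsilon}$. The best result I know is due to Mitrouskas and Pickl [2]. It gives free evolution for $t\ll\kappa^{1/2}(\log\kappa)^{-3}$ when $d=2,3$ and $\lambda^2=1/\kappa$. For $d=3$ in a fixed box, Hoang and Pickl [3] derived a polaron approximation that allows $g=1$, for times $O(1/(g\kappa))$. None of these results reaches the time $\lambda^{-2}$ at which friction acts.

Linear Boltzmann equations have been derived for random potentials [4] and for a phonon bath in $d\ge3$ [5]. For bosonic models of friction, instability of the initial state is proved in [6, 7], and slowing down of a classical particle in [8].

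### 1.3 New results

Define the jump rate
$$K(p,p')=c_d\,\frac{|\hat v(p-p')|^2}{|p-p'|}\,(p^2-p'^2)_+,\qquad c_d=\frac\pi2|S^{d-2}|,\tag{2}$$
so $c_2=\pi$ and $c_3=\pi^2$. The total rate $\Gamma(p)=\int K(p,p')\,dp'$ grows at most linearly.

Let $(X_T,p_T)$ be the Markov process in which $\dot X=2p$ and $p$ jumps with rate $K$. It does not explode, since $|p_T|$ never increases. Its law solves
$$\partial_T\mu+2p\cdot\nabla_X\mu=\int K(p',p)\,\mu(X,p')\,dp'-\Gamma(p)\mu .\tag{3}$$

**Theorem 1.** Let $\kappa\to\infty$ with $\lambda^2(\log\kappa)^3\to0$. Let $\varphi=\varphi_\kappa$ be unit vectors such that, for some random vector $(X_0,p_0)$ and all $\zeta,\eta\in\mathbb R^d$,
$$\langle\varphi,e^{i(\lambda^2\zeta y+\eta P)}\varphi\rangle\to\mathbb E\,e^{i(\zeta X_0+\eta p_0)}.\tag{4}$$
Let $0\le t=t_\kappa\le\kappa^M$ and $\lambda^2t\to T\in[0,\infty]$.

**(a) Kinetic limit.** If $T<\infty$, then for all $\zeta,\eta$,
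$$\langle\Psi_t,e^{i(\lambda^2\zeta y+\eta P)}\Psi_t\rangle\to\mathbb E\,e^{i(\zeta X_T+\eta p_T)} .$$
Thus the rescaled Wigner function of the tracer converges to the solution of (3).

**(b) Stopping.** If $T=\infty$, then $\|1(|P|\ge a)\Psi_t\|\to0$ for every $a>0$.

**(c) Sharp lifetime of free motion.** If $T=0$, then
$$\inf_{\phi\in\mathbb R}\|\Psi_t-e^{i\phi}e^{-itP^2}\varphi\otimes\Omega\|\to0 .$$
If $T>0$ and $\mathbb P(p_0\ne0)>0$, this distance stays bounded away from zero.

Condition (4) holds for every fixed $\varphi\in L^2$ of norm one, with $X_0=0$. The model of [1] is the case $d=2$, $g=1$, where $\lambda^{-2}=\sqrt{4\pi\rho}$. In $d=3$ the theorem allows couplings up to $g=o((\log\kappa)^{-3/2})$.

In the limit, the mean rate of energy loss at momentum $p$ is
$$\mathcal D(p)=c_d\int|\hat v(q)|^2\,|q|^{-1}(2pq-q^2)_+^2\,dq .$$
For radial $v$ and large $|p|$ this is asymptotically proportional to $p^2$. The friction force is then linear in the velocity, as predicted by Fermi and Teller [9].

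**Theorem 2.** Let $\kappa\to\infty$ with $\lambda^2\log\kappa\to\infty$, for example $d=3$ and $g=1$. For every fixed $\varphi$ and every $R<\infty$,
$$\sup_{\kappa^{-1/2}\le t\le\kappa^M}\|1(|P|\le R)\Psi_t\|\to0 .$$

So the three-dimensional analogue of the theorem in [1] is false at every $t>0$, even for the tracer's reduced density matrix. Theorem 2 also shows that the coupling condition in Theorem 1 is optimal up to the power of the logarithm. We do not treat the window between the two conditions, or the limit $t\to\infty$ at fixed density.

### 1.4 Method

We apply the standard pull-through formula of quantum field theory twice. This gives an exact memory term and an exact cubic remainder, both containing the full dynamics. Because the fermions outrun the tracer, the memory kernel decays like $\tau^{-2}$. This permits a Markov approximation in the spirit of Davies [10].

For $g=1$, the direct bound on the remainder exceeds the collision rate. We improve it by using fermionic norm bounds at long times and particle–hole symmetry at short times. The latter is the cancellation familiar from Tomonaga bosonization.

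Theorem 2 is a dynamical form of Anderson's orthogonality catastrophe [11]. See [12] for its role in the physics of heavy impurities.

## 2. A priori bounds

From now on $\kappa$ is large and all times are at most $\kappa^M$. We enlarge $M$ when convenient. Implicit constants do not depend on $\kappa$, $g$, times or integration variables. The letter $w$ denotes a real function in $C_c^\infty$, and $\langle x\rangle=(1+x^2)^{1/2}$.

Put $r_k=|k|-\kappa$. We use three elementary facts:

- $\kappa|r_k|\le e_k\lesssim\kappa\langle r_k\rangle^2$.
- $|r_k|+|r_h|\le|k+h|$ if $k$ and $h$ lie on opposite sides.
- The surface integral of $\langle\cdot\rangle^{-d}$ over a sphere in $\mathbb R^d$ is bounded, uniformly in the sphere.

For rapidly decaying $F$ they give
$$\int_{+-}|F(k+h)|\,dk\,dh\lesssim\kappa^{d-1},\qquad\int_{+-}\frac{|F(k+h)|}{e_k+e_h}\,dk\,dh\lesssim\kappa^{d-2}.\tag{5}$$

We have $Q(w)=B(w)+B(w)^*+D(w)$, where
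$$B(w)=\int_{+-}\hat w(-k-h)e^{i(k+h)y}b_hb_k,\qquad D(w)=\sum_ss\int_{ss}\hat w(k-l)e^{-i(k-l)y}b_k^*b_l .$$
Define
$$\omega_w(q)=\hat w(-q)\hat v(q),\qquad E(w)=-g^2\int_{+-}\frac{\omega_w(k+h)}{e_k+e_h},\qquad E=E(v).$$
The symmetry $(k,h)\to(-k,-h)$ shows that $E(w)$ is real, and (5) gives $|E|\lesssim\lambda^2\kappa$. Set $U(t)=e^{-it(H-E)}$, and redefine $\Psi_t=U(t)\Psi_0$, which changes only a phase.

We also need the bounded operators
$$A_k^s[w]=\int_s\hat w(k-l)e^{-i(k-l)y}b_l\,dl,\qquad J_k^s[w]=A_k^s[w]+A_{-k}^{-s}[w]^*,\qquad J_k^s=J_k^s[v].$$
For such an operator write $J(\sigma)=e^{i\sigma H_f}Je^{-i\sigma H_f}$.

Let $\Lambda=1+(P^2+H_f)/\kappa$ and $\|\Phi\|_n=\|\Lambda^n\Phi\|$. A family of vectors is *tame* if it is bounded in every norm $\|\cdot\|_n$. A family of operators $Y$ is *tame* if for every $n$ there is $n'$ with $\|Y\Phi\|_n\lesssim\|\Phi\|_{n'}$. For example, $P/\sqrt\kappa$ is tame. So is a Weyl operator $e^{i(\xi y+\eta P)}$, with constants polynomial in $\xi$.

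**Lemma 3.**

(a) $\int_{\mathbb R^d}\|A_k^s[w]\Phi\|^2dk\lesssim\log\kappa\,\|\Phi\|_1^2$.

(b) The operator $gQ(w)/\kappa$ is tame, and $H$ is self-adjoint on the domain of $\Lambda$. With $\tilde H=(H-E)/\kappa$, we have $\|\Phi\|_n\asymp\|\Phi\|+\|\tilde H^n\Phi\|$ for integers $n\ge0$. In particular $U(t)$ is tame, uniformly in $t\in\mathbb R$.

(c) If $\lambda^2\log\kappa\le1$, then $P^2\le H-E+C$.

(d) For $k$ on side $s$ and every $m$, the operator $\langle r_k\rangle^mJ_k^s[w]$ is tame.

(e) For $J=J_k^s[w]$, we have $\|(U(-\sigma)JU(\sigma)-J(\sigma))\Phi\|\lesssim|\sigma|\sqrt\kappa\,\|\Phi\|_1$.

*Proof.* **Pair terms.** At fixed $y$, consider $B_f=\int_{+-}f(k,h)b_hb_k$. Put
$$G_k=\int_-\frac{f(k,h)\,b_h}{e_k+e_h}\,dh\quad(|k|>\kappa),\qquad G_h=-\int_+\frac{f(k,h)\,b_k}{e_k+e_h}\,dk\quad(|h|<\kappa).$$
Then $B_f=\int e_lG_lb_l\,dl$. The norm of a fermionic annihilation operator is the $L^2$ norm of its coefficient. Cauchy–Schwarz therefore gives the first of the bounds
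$$\|B_f\Phi\|^2\le\int_{+-}\frac{|f|^2}{e_k+e_h}\;\langle\Phi,H_f\Phi\rangle,\qquad\|B_f^*\Phi\|^2\le\|B_f\Phi\|^2+\|f\|_2^2\|\Phi\|^2.\tag{6}$$
The second follows from $[B_f,B_f^*]\le\|f\|_2^2$. Kinetic bounds of this type appear in [13].

**Number-conserving terms.** Let $u\in C_c^\infty$ act by multiplication in position space, and let $\Pi=1(e\le\kappa^{-d})$. Then
$$|u|^2\le2\Pi|u|^2\Pi+2\Pi^\perp|u|^2\Pi^\perp .$$
The first term has trace $O(\kappa^{-2})$. For the second, use Cauchy–Schwarz in the convolution with $\hat u$, together with
$$\sup_p\int_{e_l>\kappa^{-d}}|\hat u(p-l)|\,e_l^{-1}dl\lesssim\frac{\log\kappa}{\kappa}.$$
This gives, uniformly under translations of $u$,
$$|u|^2\le C\frac{\log\kappa}{\kappa}\,e+Z,\qquad Z=\Pi Z\Pi\ge0,\qquad \operatorname{Tr}Z\lesssim\kappa^{-2}.\tag{7}$$
For fermions, the second quantization satisfies $d\Gamma(Z)\le\operatorname{Tr}Z$. By Plancherel, the left side of (a) is the expectation of $d\Gamma(1_s|w(\cdot-y)|^21_s)$. This proves (a).

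It also gives $\pm gD(v)\le\gamma(H_f+1)$ with $\gamma=C\log\kappa/\kappa$. Combining this with (6),
$$H_f+gQ(v)\ge E/(1-\gamma)-\gamma .$$
Since $\gamma|E|\lesssim\lambda^2\log\kappa$, this proves (c).

Next let $Y=Y_1^*Y_2$, where $Y_1=u_1(x-y)1_s$ and $Y_2=u_2(x-y)(k/\kappa)^\alpha1_s$. On each particle sector, Cauchy–Schwarz gives
$$\|d\Gamma(Y)\Phi\|^2\le\|Y_1\|^2\langle\Phi,d\Gamma(Y_2^*Y_2)\Phi\rangle+\sum_{i\ne j}\langle\Phi,(Y_1^*Y_1)_i(Y_2^*Y_2)_j\Phi\rangle .$$
Apply (7) first in the variable $i$ and then in $j$, using antisymmetry in the remaining variables to bound the sums of $Z$. The result is
$$\|d\Gamma(Y)\Phi\|\lesssim\log\kappa\,\|\Phi\|_{1+|\alpha|/2}.$$

**Proof of (b).** Commute $\Lambda^n$ through $Q(w)$. In the pair terms, commutators with $P$ and $H_f/\kappa$ multiply the kernel by factors $O(\langle k+h\rangle^2)$.

In $D(w)$, commutators with $P$ differentiate $w$. Taking $j$ commutators with $H_f/\kappa$ produces operators $d\Gamma(Y)$ as above with $|\alpha|\le j$, and leaves at most $n-j$ powers of $\Lambda$. Hence
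$$\kappa^{-1}\|gQ(w)\Phi\|_n\lesssim\lambda\|\Phi\|_{n+1/2}+\frac{\log\kappa}\kappa\|\Phi\|_{n+1}.\tag{8}$$
Thus $\|(\tilde H-\Lambda)\Phi\|_n\le\frac14\|\Phi\|_{n+1}+C_n\|\Phi\|_n$ for large $\kappa$. For $\kappa$ in a bounded range the same follows by choosing a large threshold in $\Pi$.

Kato–Rellich gives self-adjointness. For large $z=z_n$, a Neumann series around $\Lambda+z$ shows that $(\tilde H+z)^{-1}$ gains one order in each of the norms $\|\cdot\|_0,\dots,\|\cdot\|_n$. This proves (b).

**Proof of (d).** Commuting $\Lambda^n$ through $J_k^s[w]$ multiplies its coefficients by polynomials in $k\mp l$ and $e_l/\kappa$. In the creation part, $|r_k|+|r_l|\le|k+l|$, so the decay of $\hat w(k+l)$ suffices. In the annihilation part use $\langle r_k\rangle\lesssim\langle k-l\rangle(1+e_l/\kappa)$ and
$$\|b(f)\Phi\|\lesssim\|(1+e/\kappa)^{-m}f\|_2\|\Phi\|_m\qquad(m\ge1).$$
This last bound follows from $\|b(f)\|=\|f\|_2$ on $\{e\le\kappa\}$, and from $d\Gamma(e^{2m})\le H_f^{2m}$ on $\{e>\kappa\}$.

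**Proof of (e).** Differentiate $U(-\tau)J(\sigma-\tau)U(\tau)$ in $\tau$. The commutator with $Q(v)$ is a field operator of norm $O(\|v\|_\infty\|w\|_2)$. The commutator with $P^2$, applied to a vector $\Theta$, has norm $O(\|P\Theta\|+\|\Theta\|)$. Now use (b). ∎

## 3. Oscillatory integrals at the Fermi surface

Put $L_\tau=1+\tau\sqrt\kappa$ and $\beta_\tau=L_\tau/(\kappa\tau)=(\kappa\tau)^{-1}+\kappa^{-1/2}$.

**Lemma 4.** Let $G$ be a smooth Banach-space-valued function on $\{r>-\kappa:\ sr\ge0\}$, with $\|G^{(j)}(r)\|\le C_{jm}L_\tau^j\langle r\rangle^{-m}$ for all $j,m$. Then
$$I=\int e^{-i\tau|(\kappa+r)^2-\kappa^2|}\,G(r)\,(1+r/\kappa)^{d-1}dr$$
satisfies $\|I\|\lesssim\langle\kappa\tau\rangle^{-1}$. If $\kappa\tau\ge1$, then
$$I=\frac{G(0)+O(\beta_\tau)}{2i\kappa\tau}.$$
The bounds are linear in finitely many of the $C_{jm}$. The same holds with $i$ replaced by $-i$.

*Proof.* We may assume $\kappa\tau\ge1$. A smooth cutoff to $|r|\le\kappa/2$ costs less than any power of $1/\kappa$. Substitute $x=|r+r^2/(2\kappa)|$, so that the phase becomes $e^{-2i\kappa\tau x}$, and integrate by parts $n$ times.

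The first boundary term is $G(0)/(2i\kappa\tau)$. The others are $O(\beta_\tau^j/(\kappa\tau))$ with $j\ge1$. The remainder is $O(\beta_\tau^n)$. Since $\tau\le\kappa^M$, this is $O((\kappa\tau)^{-2})$ for $n\ge4M+4$. ∎

Call a function $F(k,k')$ on a product of two sides an *amplitude* if, for all $\alpha,\alpha',m$,
$$\|\partial_k^\alpha\partial_{k'}^{\alpha'}F\|\lesssim L_\tau^{|\alpha|}L_{\tau'}^{|\alpha'|}\langle k+k'\rangle^{-m}\langle r_{k'}\rangle^{-m}.\tag{9}$$
Let $\mathbf n,\mathbf n'$ be the directions of $k,k'$. Then $F$ decays rapidly in $r_k$, $r_{k'}$ and $\kappa|\mathbf n+\mathbf n'|$. Applying Lemma 4 in both radial variables and integrating over the directions gives
$$\Big\|\iint e^{\pm i\tau e_k-i\tau'e_{k'}}F\,dk\,dk'\Big\|\lesssim\frac{\kappa^{d-1}}{\langle\kappa\tau\rangle\langle\kappa\tau'\rangle}.\tag{10}$$

For a function of one variable $q$, define
$$\mathcal C_\tau[F]=g^2\int_{+-}e^{-i\tau(e_k+e_h)}F(k+h)\,dk\,dh,\qquad\mathcal S_\kappa[F]=\kappa^{d-1}\iint F(\kappa\mathbf n+\kappa\mathbf n')\,d\mathbf n\,d\mathbf n'.$$
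Say that $F$ has *size $a$* if $\|\partial^\alpha F(q)\|\lesssim aL_\tau^{|\alpha|}\langle q\rangle^{-m}$ for all $\alpha,m$. For such $F$ the same argument gives
$$\|\mathcal C_\tau[F]\|\lesssim a\lambda^2(\tau+\kappa^{-1})^{-2},\tag{11}$$
$$\mathcal C_\tau[F]=-\frac{\lambda^2}{4\tau^2}\big(\mathcal S_\kappa[F]+O(a\beta_\tau)\big)\qquad(\kappa\tau\ge1).\tag{12}$$
The sphere $\kappa\mathbf n+\kappa S^{d-1}$ converges locally to the hyperplane $\mathbf n^\perp$. So, for fixed continuous and rapidly decaying $F$,
$$\mathcal S_\kappa[F]\to\int d\mathbf n\int_{\mathbf n^\perp}F=|S^{d-2}|\int\frac{F(q)}{|q|}\,dq.\tag{13}$$

Finally,
$$-i\int_0^t\mathcal C_\tau[\omega_w]\,d\tau=E(w)+O\Big(\frac{\lambda^2}{t+\kappa^{-1}}\Big).\tag{14}$$
Indeed, the difference equals $g^2\int_{+-}\omega_w\,e^{-it(e_k+e_h)}/(e_k+e_h)$. A smooth cutoff of $\omega_w$ to $|q|\le\kappa/4$ has negligible cost. After it, the proof of Lemma 4 needs no further cutoff and works with $1$ in place of $L_\tau$. So (11) holds for all $\tau$. Integrate it from $t$ to $\infty$ and use the Riemann–Lebesgue lemma.

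## 4. Eliminating the gas

Until the end of Section 5, $\|\varphi\|\le1$ and $\hat\varphi$ is supported in a fixed ball. Thus $\Psi_0$ is tame.

We allow the tracer to be kicked once, at a time $t_1$, by a Weyl operator $W_1=e^{i(\xi_1y+\eta_1P)}$. The kicked propagator is
$$\mathcal U(t,t')=U(t-t_1)W_1U(t_1-t')\quad\text{if }t'<t_1\le t,$$
and $U(t-t')$ otherwise. We call $\Phi_t=\mathcal U(t,0)\Psi_0$ a *kicked solution*. In this section, constants depend polynomially on all Weyl parameters and linearly on a Schwartz seminorm of $w$.

Put $\mathcal U^q=e^{iqy}\mathcal Ue^{-iqy}$, define $U^q$ in the same way, and let $\Delta_q=\Delta_q(P)=q^2-2qP$. Then $U^q$ is generated by $H-E+\Delta_q$, and
$$\nabla_qU^q(\tau)=-2i\int_0^\tau U^q(\tau-\sigma)(q-P)U^q(\sigma)\,d\sigma .$$
Conjugation multiplies the kick by $e^{-i\eta_1q}$. Iterating, we find that
$$L_\tau^{-|\alpha|}\,\partial_q^\alpha\,\mathcal U^q(t,t-\tau)\ \text{ is tame, with constants polynomial in }q.\tag{15}$$

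**Proposition 5.** Let $\Phi,\Phi'$ be kicked solutions, and define $\mathcal R$ by
$$gB(w)\Phi_t=-i\int_0^t\mathcal C_\tau\big[\omega_w(q)\,\mathcal U^q(t,t-\tau)\Phi_{t-\tau}\big]d\tau+\mathcal R .$$

(a) We have $\|\mathcal R\|+|\langle\Phi'_{t'},gD(w)\Phi_t\rangle|\lesssim g\lambda^2\log^2\kappa$.

(b) Suppose $\Phi=\Psi$ and $t,t'\ge1$. For tame $\Theta$ and $W=e^{i(\xi y+\eta P)}$,
$$|\langle\Theta,\mathcal R\rangle|+|\langle W^*\Psi_{t'},gD(w)\Psi_t\rangle|\lesssim\lambda^2\kappa^{-1/100}.$$

*Proof.* **Step 1: exact formulas.** For $k$ on side $s$ we have $[b_k,Q(v)]=sJ_k^s$. The kick commutes with $b_k$, and $b_k\Psi_0=0$. Duhamel's formula gives
$$b_k\Phi_t=-igs\int_0^te^{-i\tau e_k}\,\mathcal U(t,t-\tau)J_k^s\,\Phi_{t-\tau}\,d\tau.\tag{16}$$
There is an analogous formula for $b_hb_k\Phi_t$, with phase $e^{-i\tau(e_k+e_h)}$ and commutator
$$[b_hb_k,Q(v)]=\hat v(k+h)e^{-i(k+h)y}-J_k^+b_h-J_h^-b_k\qquad(|h|<\kappa<|k|).$$
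These formulas are first derived after smearing with bounded, compactly supported functions, and then hold almost everywhere. Lemma 3(d) makes the integrals below absolutely convergent.

The first term of the commutator gives the main term in the proposition. Inserting (16) into the other two gives
$$\begin{aligned}\mathcal R=g^3\sum_ss\int_{0<\tau<\tau'<t}\int_{-s}dk\int_sdk'\;&\hat w(-k-k')\,e^{-i\tau e_k-i\tau'e_{k'}}\,e^{i(k+k')y}\\&\times\mathcal U(t,t-\tau)J_k^{-s}\,\mathcal U(t-\tau,t-\tau')J_{k'}^s\Phi_{t-\tau'}.\end{aligned}\tag{17}$$
Using (16) on both sides of the scalar product, and replacing $k$ by $-k$, gives
$$\begin{aligned}\langle\Phi'_{t'},gD(w)\Phi_t\rangle=g^3\sum_ss&\int_0^{t'}d\tau\int_0^td\tau'\int_{ss}\hat w(-k-k')\,e^{i\tau e_k-i\tau'e_{k'}}\\&\times\big\langle\mathcal U'(t',t'-\tau)J_{-k}^s\Phi'_{t'-\tau},\,e^{i(k+k')y}\,\mathcal U(t,t-\tau')J_{k'}^s\Phi_{t-\tau'}\big\rangle.\end{aligned}\tag{18}$$

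**Step 2: proof of (a).** Without the energy phases, both integrands are amplitudes. To see this for (17), shift $(k,k')$ by $(z,z')$ and write
$$e^{i(z+z')y}\,\mathcal U_1J_{k+z}\,\mathcal U_2J_{k'+z'}=\mathcal U_1^{z+z'}(e^{izy}J_{k+z})\,\mathcal U_2^{z'}(e^{iz'y}J_{k'+z'}).$$
At $z=0$ we have $\partial_z^\alpha(e^{izy}J_{k+z})=(-i)^{|\alpha|}J_k[x^\alpha v]$. So (9) follows from (15) and Lemma 3(d). The same argument applies to each factor in (18).

Now (10) and the time integrations give the bound $g^3\kappa^{d-3}\log^2\kappa=g\lambda^2\log^2\kappa$.

**Step 3: long times in (b).** Put $N=\kappa^{1/20}$ and $\theta=N^2/\kappa$. Consider the region $\tau'\ge\max(\tau,\theta)$. In (18), the region $\tau\ge\max(\tau',\theta)$ is treated symmetrically.

Apply Lemma 4 to the radial $k'$-integral. Its error term, after another use of Lemma 4 in $k$, contributes $O(g\lambda^2\beta_\theta\log^2\kappa)$. In the leading term $|k'|=\kappa$, and the $\tau'$-integration produces the vector
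$$\Xi=\int_{\max(\tau,\theta)\le\tau'\le t}U(\tau')J_{k'}^sU(-\tau')\Psi_t\,\frac{d\tau'}{\tau'}.$$
In (17) it appears as $U(-\tau)\Xi$.

Let $\theta_1=N/\kappa$. The average of $J_{k'}^s(-\sigma)$ over $0\le\sigma\le\theta_1$ has coefficients bounded by $|\hat v(k'\mp l)|\min(1,2/(\theta_1e_l))$. Their $L^2$ norms, and hence the operator norm of the average, are $O(N^{-1/2})$.

Divide the $\tau'$-range into intervals of length $\theta_1$. Replacing $1/\tau'$ by a constant on each interval, and dropping an incomplete last interval, costs $O(\theta_1/\theta)$. Lemma 3(e) then gives
$$\|\Xi\|\lesssim(N^{-1/2}+\theta_1\sqrt\kappa)\log\kappa+N^{-1}\lesssim N^{-1/2}\log\kappa .$$
Also $\|\Xi\|_{2n}\lesssim\log\kappa$. By interpolation,
$$\|\Xi\|_n\lesssim N^{-1/4}\log\kappa\qquad\text{for every }n.\tag{19}$$
Apply Lemma 4 in $k$ with this vector in place. The leading term contributes $O(g\lambda^2N^{-1/4}\log^2\kappa)$, which is sufficient.

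**Step 4: short times in (b).** Now $\tau,\tau'\le\theta$. The factor $g^3$ and the time integrals contribute at most
$$g^3\theta^2=g\lambda^2N^4\kappa^{1-d}.$$
So it suffices to bound the momentum integral, summed over $s$, by $C\kappa^{d-1}N^3\kappa^{-1/2}$.

By (9) we may restrict to $|r_{k'}|\le N$. This region has measure $O(N\kappa^{d-1})$ with respect to $|\hat w(-k-k')|\,dk\,dk'$. By Lemma 3(e), we may replace each $U(\tau)JU(-\tau)$ by $J(-\tau)$, at a cost $O(N\kappa^{d-1}\theta\sqrt\kappa)$. This is within the required bound.

Write $x_l=s(l^2-\kappa^2)$. Both momentum integrals now have the form
$$\sum_ss\iint\hat w(-k-k')\,e^{i\tau x_k-i\tau'x_{k'}}\big\langle\Theta,\,e^{i(k+k')y}J_k^{-s}[u](-\tau)\,J_{k'}^s(-\tau')\Psi_t\big\rangle,\tag{20}$$
with $x_{k'}>0$. For (17), $u=v$ and $x_k<0$. For (18), $u=v(\cdot+\eta)$, $\Theta=W^*\Psi_{t'}$ and $x_k>0$. Here we used $W^*J_k^s[v]W=J_k^s[v(\cdot+\eta)]$ and $J_{-k}^s[u]^*=J_k^{-s}[u]$.

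Normal order the product in (20). In each normal-ordered term, an annihilation operator acts on $\Psi_t$ or on $\Theta$, and the other factor is bounded. By Cauchy–Schwarz and Lemma 3(a), these terms contribute $O((N\kappa^{d-1}\log\kappa)^{1/2})$. This suffices because $d\ge2$.

What remains is the contraction
$$e^{-i(k+k')y}\int_{x_l<0}\hat u(k-l)\,\hat v(k'+l)\,e^{i(\tau'-\tau)x_l}\,dl .$$
Since $|r_{k'}|\le|k'+l|$, the restriction on $k'$ can be removed again. Substitute $k=l+q$ and $k'=q'-l$. The contribution to (20) becomes
$$\langle\Theta,\Psi_t\rangle\iint\hat w(-q-q')\hat u(q)\hat v(q')\,(I_+-I_-)\,dq\,dq',\qquad I_s=\int G(x_l,x_{l+q},x_{l-q'})\,dl,$$
where
$$G(a_0,a_1,a_2)=1(a_0<0)\,1(\mp a_1>0)\,1(a_2>0)\,e^{i(\tau'-\tau)a_0+i\tau a_1-i\tau'a_2}.$$
The upper sign belongs to (17) and the lower to (18). In either case $G$ does not depend on $s$.

Write $l=(\kappa+r)\mathbf n$. Then $|r|\le|q'|$ on the support, and
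$$x_{l+q}=2\kappa s(r+\mathbf nq)+s|r\mathbf n+q|^2 .$$
Drop the quadratic terms in all three arguments, and replace the Jacobian by $\kappa^{d-1}$. Up to factors polynomial in $q,q'$, this changes the phase by $O(\theta)$, the Jacobian by a relative $O(1/\kappa)$, and the indicators on an $r$-set of length $O(1/\kappa)$. Hence
$$I_s=\kappa^{d-1}\iint G\big(2\kappa sr,\,2\kappa s(r+\mathbf nq),\,2\kappa s(r-\mathbf nq')\big)\,dr\,d\mathbf n+O\big(\kappa^{d-1}\theta\langle q\rangle^C\langle q'\rangle^C\big).$$
The substitution $(r,\mathbf n)\to(-r,-\mathbf n)$ shows that the main term is independent of $s$. It cancels in $I_+-I_-$, which proves (b). ∎

### Consequences

For $0<\varepsilon\le1$ define the time average
$$\Psi_t^\varepsilon=\frac1\varepsilon\int_0^\varepsilon\Psi_{t+\sigma}\,d\sigma .$$
Proposition 5 remains true with $\Psi_0^\varepsilon$ in place of $\Psi_0$, up to an additional error $O(\lambda^2/(t+\kappa^{-1}))$ in $\mathcal R$, uniformly in $\varepsilon$. Indeed, $\mathcal U(t,0)\Psi_0^\varepsilon$ is an average of kicked solutions at times $t+\sigma$. The part $\tau>t$ of their main terms is bounded by (11).

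Let $\Phi$ be a kicked solution, averaged or not. Let $V\ge1$ be such that $P\Phi_\sigma/V$ is tame, uniformly in $\sigma$. One can always take $V=\sqrt\kappa$. Put $\vartheta=e^{-i\eta_1q}$ if $t-\tau<t_1\le t$, and $\vartheta=1$ otherwise.

Let $\tilde{\mathcal U}^q$ be the propagator of $H-E+\Delta_q$ with the same kick $W_1$. Then $\mathcal U^q(t,t-\tau)=\vartheta\,\tilde{\mathcal U}^q(t,t-\tau)$, and Duhamel's formula gives
$$\mathcal U^q(t,t-\tau)\Phi_{t-\tau}-\vartheta\Phi_t=-i\vartheta\int_0^\tau\tilde{\mathcal U}^q(t,t-\sigma)\Delta_q\Phi_{t-\sigma}\,d\sigma.\tag{21}$$
After multiplication by $\omega_w$, this has size $\min(1,V\tau)$. Put $\ell=\log\kappa+g\log^2\kappa$. By (11) and Proposition 5(a),
$$gB(w)\Phi_t=-i\int_0^t\mathcal C_\tau[\omega_w\vartheta]\,d\tau\;\Phi_t+O\Big(\lambda^2V\ell+\frac{\lambda^2}{t+\kappa^{-1}}\Big).\tag{22}$$
If $\eta_1=0$, then (14) lets us replace the scalar coefficient by $E(w)$.

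Let $W=e^{i(\xi y+\eta P)}$ and $w_\eta=v(\cdot+\eta)-v$. Since $W^*yW=y-\eta$,
$$[Q(v),W]=WB(w_\eta)-B(w_{-\eta})^*W+WD(w_\eta).\tag{23}$$
Here $\omega_{w_\eta}=(e^{-i\eta q}-1)|\hat v|^2$, so $E(w_\eta)=E(w_{-\eta})$. These constants cancel when (22) is inserted into (23).

The Schwartz seminorms of $w_\eta/|\eta|$ grow polynomially in $\eta$. Therefore, if $\Phi'$ has no kick, $\Phi$ has $\eta_1=0$, and $V$ is admissible for both,
$$|\langle\Phi'_t,g[Q(v),W]\Phi_t\rangle|\lesssim|\eta|\,\lambda^2\Big(V\ell+\frac1{t+\kappa^{-1}}\Big).\tag{24}$$
For the $D$-term, we regarded $W^*\Phi'_t$ as a solution kicked at time $t$.

## 5. The Markov approximation

Assume now that $\lambda^2\log^3\kappa\to0$. If $d=2$, then $\lambda\le\kappa^{-1/2}$. If $d\ge3$, then $g\le\lambda$, so $\ell\lesssim\log\kappa$. In both cases
$$\lambda\sqrt\ell\,\log\kappa\to0 .$$

The initial state has excess energy of order $\lambda^2\kappa$ above $E$, which may be large. The time average removes it.

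**Lemma 6.**

(a) For averaged solutions with $\eta_1=0$, one can take $V=\varepsilon^{-1/2}$.

(b) For all $t$, $\|\Psi_t^\varepsilon-\Psi_t\|^2\lesssim\varepsilon+\lambda^2\ell+\kappa^{-1}$.

*Proof.* (a) Suppose $\Phi$ is tame and $\|(H-E)\Phi\|\lesssim1/\varepsilon$. By Lemma 3(c),
$$\|P\tilde H^n\Phi\|^2\le\langle\tilde H^{2n}\Phi,(H-E+C)\Phi\rangle\lesssim1/\varepsilon .$$
The commutator $[\tilde H,P]$ is a constant multiple of $gQ(\nabla v)/\kappa$, so it is tame. Lemma 3(b) gives $\|P\Phi\|_n\lesssim\varepsilon^{-1/2}$.

The hypothesis holds before the kick, because $(H-E)\Psi_0^\varepsilon=i(\Psi_\varepsilon-\Psi_0)/\varepsilon$. It holds afterwards because $(H-E)e^{i\xi_1y}=e^{i\xi_1y}(H-E+\Delta_{-\xi_1})$.

(b) Let $a(t)=\langle\Psi_0,\Psi_t\rangle$. For $0<\sigma\le1$,
$$a(2\sigma)-a(\sigma)=-i\sigma\langle\Psi_0,(P^2+gB(v)-E)\Psi_\sigma^\sigma\rangle .$$
By (a) and (22), this is $O(\sigma+\lambda^2\ell\sqrt\sigma+\lambda^2)$. Sum over dyadic scales down to $\kappa^{-2}$, and below that scale use $|a(\sigma)-a(0)|\lesssim\kappa\sigma$. We obtain
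$$\|\Psi_\sigma-\Psi_0\|^2\le2|a(\sigma)-a(0)|\lesssim\sigma+\lambda^2\ell+\kappa^{-1}.$$
Average over $\sigma\le\varepsilon$ and apply $U(t)$. ∎

Fix $\varepsilon$ and put $\Phi_t=\Psi_t^\varepsilon$. Constants may now depend on $\varepsilon$. Fix an even function $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. For fixed $\tau_0\ge1$ define
$$\Sigma_w(p)=-i\int_0^\infty\chi(\tau/\tau_0)\,\mathcal C_\tau\big[\omega_w(q)e^{-i\tau\Delta_q(p)}\big]\,d\tau .$$

**Lemma 7.** For tame $\Theta$, uniformly in $\tau_0+1\le t\le\kappa^M$,
$$|\langle\Theta,(gB(w)-\Sigma_w(P))\Phi_t\rangle|\le\lambda^2\big(C/\tau_0+o(1)\big),$$
where $C$ does not depend on $\tau_0$.

*Proof.* Use Proposition 5(b) for the averaged solution, and insert $\chi(\tau/\tau_0)$ into the main term. By (11), this costs $O(\lambda^2/\tau_0)$. It remains to show that $\int_0^{\tau_0}\|\mathcal C_\tau[F_\tau]\|\,d\tau=o(\lambda^2)$, where
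$$F_\tau(q)=\omega_w(q)\big(U^q(\tau)\Phi_{t-\tau}-e^{-i\tau\Delta_q}\Phi_t\big).$$
By (21), its analogue for $e^{-i\tau\Delta_q}$, and Lemma 6(a), $F_\tau$ has size $\tau$. Its undifferentiated norm is much smaller, as we now show.

Put $W_\sigma=e^{-i\sigma P^2}e^{iqy}e^{i\sigma P^2}=e^{iq(y-2\sigma P)}$ and
$$f(\sigma)=\langle\Phi_{t-\tau+\sigma},\,W_\sigma U(\sigma)e^{-iqy}\Phi_{t-\tau}\rangle .$$
Then
$$\|U^q(\tau)\Phi_{t-\tau}-e^{-i\tau\Delta_q}\Phi_t\|^2=2\operatorname{Re}\big(f(0)-f(\tau)\big).$$
The derivative $f'(\sigma)$ is the matrix element of $ig[Q(v),W_\sigma]$ between an unkicked solution and one kicked by $e^{-iqy}$. Since $t-\tau\ge1$, (24) gives $|f'(\sigma)|\lesssim\sigma\lambda^2\ell\langle q\rangle^C$. Consequently, for every $m$,
$$\|F_\tau(q)\|\lesssim\tau\lambda\sqrt\ell\,\langle q\rangle^{-m}.\tag{25}$$

Fix $A\ge1$. For $\tau\le A/\kappa$, use (25) and (5). For $\tau\ge A/\kappa$, use (12), and bound $\mathcal S_\kappa[F_\tau]$ by (25). This gives
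$$\lambda^{-2}\int_0^{\tau_0}\|\mathcal C_\tau[F_\tau]\|\,d\tau\lesssim(A^2+\log\kappa)\lambda\sqrt\ell+A^{-1}+\kappa^{-1/2}\log\kappa .$$
Let $\kappa\to\infty$ and then $A\to\infty$. ∎

**Lemma 8 (golden rule).** For a Schwartz function $\omega$ and $a>0$, put
$$m_a(p)=\lambda^{-2}\int_{\mathbb R}\chi(\tau/a)\,\mathcal C_\tau\big[\omega(q)e^{-i\tau\Delta_q(p)}\big]\,d\tau .$$
Then $|m_{\tau_0}(p)|\lesssim\langle p\rangle\langle p/\sqrt\kappa\rangle^C$. As $\kappa\to\infty$, $m_{\tau_0}$ converges locally uniformly to
$$c_d\int\frac{\omega(q)}{|q|}\,(-\Delta_q(p))_+\,dq+O(1/\tau_0),$$
where the error is uniform in $p$.

*Proof.* Let $\delta_a(x)=(2\pi)^{-1}\int\chi(\tau/a)e^{-i\tau x}d\tau$. This is an approximate delta function of width $1/a$. Use the energies $e,e'$ and the directions of $k,h$ as variables, and put $q=k+h$. Then
$$m_a(p)=\frac\pi2\iint de\,de'\Big(\frac{|k||h|}{\kappa^2}\Big)^{d-2}\kappa^{d-1}\iint d\mathbf n\,d\mathbf n'\;\omega(q)\,\delta_a\big(e+e'+\Delta_q(p)\big).\tag{26}$$
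We have
$$|\delta_a(e+e'+\Delta)|\lesssim a\,\langle a(e+e')\rangle^{-3}\langle a\Delta\rangle^3 .$$
For $a=1/\langle p\rangle$, the last factor is $O(\langle q\rangle^6)$, so $|m_a(p)|\lesssim\langle p\rangle$.

The difference $m_{\tau_0}-m_{1/\langle p\rangle}$ involves only $|\tau|\ge1/(2\langle p\rangle)$. Each $q$-derivative of $e^{-i\tau\Delta_q(p)}$ costs at most $CL_{|\tau|}\langle q\rangle\langle p/\sqrt\kappa\rangle$. So (11) bounds this difference by $C\langle p\rangle\langle p/\sqrt\kappa\rangle^C$.

For fixed $e,e'$ we have $q=\kappa(\mathbf n+\mathbf n')+O(1/\kappa)$. Dominated convergence and (13) show that (26) tends, locally uniformly in $p$, to
$$c_d\int\frac{\omega(q)}{|q|}\int_0^\infty x\,\delta_a\big(x+\Delta_q(p)\big)\,dx\,dq .$$
The inner integral equals $(-\Delta_q(p))_++O(1/a)$. ∎

## 6. Proof of Theorem 1

**Reduction.** By (4) and Lévy's continuity theorem, the initial momentum distributions are tight. Fix $\delta>0$. Cut off $\varphi$ to a large momentum ball, and then choose $\varepsilon$ small. By Lemma 6(b), the resulting averaged solution $\Phi_t$ is within $\delta$ of the original $\Psi_t$ for all $t$, once $\kappa$ is large. We analyze $\Phi_t$ and let $\delta\to0$ at the end.

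**The approximate equation.** Fix $\zeta$, put $\xi=\lambda^2\zeta$, and define complex measures on $\mathbb R^d$ by
$$\nu_t(f)=\langle\Phi_t,e^{i\xi y/2}f(P)e^{i\xi y/2}\Phi_t\rangle .$$
Lemma 6(a) and Cauchy–Schwarz give $\int\langle p\rangle^2d|\nu_t|\le C$. For $f_\eta(p)=e^{i\eta p}$ we have $\nu_t(f_\eta)=\langle\Phi_t,W\Phi_t\rangle$, where $W=e^{i(\xi y+\eta P)}$.

For $t\ge\tau_0+1$, combine (23), Lemma 7 and Proposition 5(b):
$$\partial_t\nu_t(f_\eta)=\nu_t(2i\xi p\,f_\eta)+\big\langle\Phi_t,\big(iW\Sigma_{w_\eta}(P)-i\Sigma_{w_{-\eta}}(P)^*W\big)\Phi_t\big\rangle+\lambda^2\big(O(1/\tau_0)+o(1)\big).$$
Commuting $\Sigma_w(P)$ with $e^{i\xi y/2}$ shifts $P$ by $\pm\xi/2$. This changes the argument of $\mathcal C_\tau$ by a function of size $\tau|\xi|$. By (11), it costs $O(|\xi|\lambda^2\log\kappa)=o(\lambda^2)$. Moreover,
$$i\Sigma_{w_\eta}-i\overline{\Sigma_{w_{-\eta}}}=\lambda^2m_{\tau_0}\qquad\text{with }\omega=(e^{-i\eta q}-1)|\hat v|^2 .$$
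Lemmas 6(a) and 8 give $\|m_{\tau_0}(P)e^{i\xi y/2}\Phi_t\|\lesssim1$. So the region $|p|>R$ contributes $O(1/R)$ to $\nu_t(m_{\tau_0}f_\eta)$, and we may replace $m_{\tau_0}$ by its limit.

By (24), the total change of $\nu_t(f_\eta)$ during $0\le t\le\tau_0+1$ is $o(1)$. Let $\kappa\to\infty$ and then $\tau_0\to\infty$. For any starting times $t_0\le\kappa^M$ we obtain, locally uniformly in $T$,
$$\nu_{t_0+T/\lambda^2}(f_\eta)=\nu_{t_0}(f_\eta)+\int_0^T\nu_{t_0+S/\lambda^2}(\mathcal Lf_\eta)\,dS+o(1),\tag{27}$$
where
$$\mathcal Lf(p)=2i\zeta p\,f(p)+\int K(p,p')\big(f(p')-f(p)\big)\,dp'.$$

**The limit.** The function $\mathcal Lf_\eta$ is continuous and $O(\langle p\rangle)$. Use the second-moment bound and Arzelà–Ascoli, with a diagonal argument over $\eta$. Every subsequence has a further subsequence along which $\nu_{t_0+T/\lambda^2}$ converges weakly to some $\bar\nu_T$, locally uniformly in $T$.

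The second-moment bound also lets us pass to the limit in (27). Since the Fourier transform is injective, we get an identity of finite measures:
$$\bar\nu_T=\bar\nu_0+\int_0^T\big((2i\zeta p-\Gamma)\bar\nu_S+K^*\bar\nu_S\big)\,dS,\qquad K^*\nu(dp')=\int K(p,p')\,\nu(dp)\,dp'.\tag{28}$$

Solutions with locally bounded first absolute moment are unique. Indeed, let $\nu$ be the difference of two solutions with the same initial value. Variation of constants gives
$$|\nu_T|\le\pi_T:=\int_0^Te^{-(T-S)\Gamma}K^*|\nu_S|\,dS .$$
By Fubini,
$$\pi_T(1)+\int_0^T\pi_S(\Gamma)\,dS=\int_0^T|\nu_S|(\Gamma)\,dS\le\int_0^T\pi_S(\Gamma)\,dS .$$
The middle term is finite, so $\pi_T=0$.

The jump process provides a solution of (28). Therefore
$$\bar\nu_T(f)=\int\mathbb E_p\Big[e^{2i\zeta\int_0^Tp_S\,dS}f(p_T)\Big]\,\bar\nu_0(dp).\tag{29}$$

**Proof of (a).** Take $t_0=0$. By (4), $\bar\nu_0$ is within $2\delta$ in total variation of the measure $f\mapsto\mathbb E[e^{i\zeta X_0}f(p_0)]$. Apply (29) with $f=f_\eta$ and let $\delta\to0$.

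**Proof of (b).** Since $\hat v$ is real analytic and not identically zero, it is nonzero almost everywhere. Thus $\mathcal D$ is continuous and strictly positive away from $0$. We have $\partial_T\mathbb E|p_T|^2=-\mathbb E\mathcal D(p_T)$, and $|p_T|$ is nonincreasing. So for $|p|\le R$,
$$\mathbb P_p(|p_T|\ge a)\le\frac{R^2}{T\,\mathcal D_{a,R}},\qquad\mathcal D_{a,R}=\min_{a\le|p'|\le R}\mathcal D(p')>0 .$$
Take $\zeta=0$ and $t_0=t_\kappa-T_1/\lambda^2$, with $T_1$ fixed. The second moment of $\bar\nu_0$ is bounded independently of $T_1$. By (29),
$$\limsup_{\kappa\to\infty}\|1(|P|\ge a)\Phi_{t_\kappa}\|^2\le\frac C{R^2}+\frac{R^2}{T_1\mathcal D_{a,R}} .$$
Let $T_1\to\infty$, then $R\to\infty$, and then $\delta\to0$.

**Proof of (c).** Take $\tau_0=1$. For bounded $p$ we claim that
$$|\Sigma_v(p)-\operatorname{Re}\Sigma_v(0)|\lesssim\lambda^2 .$$
Lemma 8 gives $|\operatorname{Im}\Sigma_v(0)|\lesssim\lambda^2$. In $\Sigma_v(p)-\Sigma_v(0)$, the symmetry $q\to-q$ replaces the factor $e^{2i\tau qp}-1$ by $\cos(2\tau qp)-1$. The argument of $\mathcal C_\tau$ then has size $\tau^2$, and (11) proves the claim.

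With the cut-off $\varphi$, put $\Theta_t=e^{-it(P^2+\operatorname{Re}\Sigma_v(0)-E)}\varphi\otimes\Omega$. Then
$$\partial_t\langle\Theta_t,\Phi_t\rangle=-i\langle\Theta_t,(gB(v)-\operatorname{Re}\Sigma_v(0))\Phi_t\rangle .$$
For $t\ge2$ this is $O(\lambda^2)$, by Lemma 7 and the claim. By (11) and (14), $|\Sigma_v(0)-E|\lesssim\lambda^2\log\kappa$. So (22) shows that the integral over $[0,2]$ is $o(1)$.

The overlap therefore changes by $O(\lambda^2t)+o(1)$. It is initially $1-O(\delta)$, which proves the assertion for $T=0$.

Conversely, $\Gamma(p)>0$ for $p\ne0$, and every jump strictly lowers $|p|$. If $T>0$ and $\mathbb P(p_0\ne0)>0$, parts (a) and (b) show that the limiting momentum law differs from that of $p_0$. Free evolution preserves the momentum law, so the distance in (c) cannot tend to zero along any subsequence. ∎

## 7. Proof of Theorem 2

Sections 2–4 did not use the coupling hypothesis of Theorem 1. By density we may assume that $\hat\varphi$ has compact support. We use unaveraged solutions and $V=\sqrt\kappa$.

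Fix $\eta\ne0$ and $W=e^{i\eta P}$. For $t\ge\kappa^{-1/2}$, put
$$f(\sigma)=\langle\Psi_{t+\sigma},W\,U(\sigma)W^*\Psi_t\rangle .$$
Since $W$ commutes with $P^2$, the derivative $f'$ is a matrix element of $ig[Q(v),W]$. The right-hand solution is kicked at time $t$ with $\eta_1=-\eta$. So in (22), $\vartheta=1$ for $\tau\le\sigma$, and $\vartheta=e^{i\eta q}$ for $\tau>\sigma$.

Insert (22) and (14) into (23), and bound the $D$-term by Proposition 5(a). The constants $E(w_{\pm\eta})$ cancel, leaving
$$f'(\sigma)=\int_\sigma^{t+\sigma}\mathcal C_\tau\big[\,|e^{i\eta q}-1|^2|\hat v(q)|^2\,\big]\,d\tau\;f(\sigma)+O(\sqrt\kappa\log^2\kappa).$$
By (12), for $\kappa^{-0.9}\le\sigma\le\kappa^{-0.7}$,
$$f'(\sigma)=-\frac{\alpha_\kappa\lambda^2}{\sigma}f(\sigma)+O\Big(\frac1{\kappa\sigma^2}+\sqrt\kappa\log^2\kappa\Big),\qquad\alpha_\kappa=\tfrac14\mathcal S_\kappa\big[|e^{i\eta q}-1|^2|\hat v|^2\big].$$
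By (13), $\alpha_\kappa$ has a positive limit. Integrate from $\kappa^{-0.9}$, using $|f|\le1$. Uniformly in $t$ and in $\kappa^{-0.8}\le\sigma\le\kappa^{-0.7}$,
$$|f(\sigma)|\le\exp\big(-\tfrac1{10}\alpha_\kappa\lambda^2\log\kappa\big)+O(\kappa^{-0.1})\longrightarrow0.\tag{30}$$

Put $\Xi_t=U(-t)W^*\Psi_t$, so that $f(\sigma)=\langle\Xi_{t+\sigma},\Xi_t\rangle$. In an interval of length $\kappa^{-0.7}$, the proportion of pairs of times closer than $\kappa^{-0.8}$ tends to zero. Hence (30) shows that the average of $\Xi_{t'}$ over $t'\in[t,t+\kappa^{-0.7}]$ tends to zero in norm.

The average of $\langle\Xi_{t'},\Psi_0\rangle=\langle\Psi_{t'},W\Psi_{t'}\rangle$ therefore also tends to zero. By (24), this function varies by only $O(\kappa^{-0.2}\log^2\kappa)$ on the interval. Thus
$$\sup_{\kappa^{-1/2}\le t\le\kappa^M}|\langle\Psi_t,e^{i\eta P}\Psi_t\rangle|\to0\qquad\text{for every }\eta\ne0 .$$
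Integrate against a Gaussian in $\eta$. Dominated convergence gives $\sup_t\langle\Psi_t,e^{-P^2}\Psi_t\rangle\to0$ over the same times, which proves the theorem. ∎
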